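\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newcommand{\bS}{\mathbf S}
\newcommand{\fA}{\mathfrak A}
\newcommand{\cG}{\mathcal G}
\newcommand{\oG}{\overline{\mathcal G}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\bH}{\mathbb H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\hc}{\mathrm{h.c.}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cre}{cr}
\allowdisplaybreaks

\title{The One-Third Magnetization Plateau of the Triangular
Heisenberg Antiferromagnet at Large Spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
For every sufficiently large spin, we prove that the ground state
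magnetization of the isotropic Heisenberg antiferromagnet on the triangular
lattice is exactly one third of its saturation value on an interval of magnetic
fields. The endpoints of the interval are asymptotically those predicted by
Chubukov and Golosov. The plateau is absent from the classical model and is
created by zero-point fluctuations.
\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1991 Chubukov and Golosov \cite{CG} predicted that quantum fluctuations
produce a flat piece in the magnetization curve of the triangular Heisenberg
antiferromagnet. This plateau has since been measured in Cs$_2$CuBr$_4$
\cite{On} and Ba$_3$CoSb$_2$O$_9$ \cite{Sh}. It is one of the standard examples
of quantum order by disorder.

The model has a spin $\bS_x$ of magnitude $S\in\frac12\mathbb N$ at each site
of the triangular lattice, and the Hamiltonian
\begin{equation}\label{ham}
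H=\sum_{\langle x,y\rangle}\bS_x\cdot\bS_y-h\sum_xS^3_x .
\end{equation}
By a \emph{ground state} we mean a translation invariant state of the infinite
system with minimal energy per site. Its \emph{magnetization} $m$ is the
expectation of $S^3_x$. The ground state energy per site is concave in $h$, and
$-m$ is a supergradient of it. In particular, $m$ is non-decreasing in $h$. If
all ground states have the same $m$, this number is also the thermodynamic limit
of the magnetization per site in finite volume.

For classical spins, $m=h/9$ when $0\le h\le 9S$, so there is no plateau. At
$h=3S$ the classical minimizers have directions $s_1,s_2,s_3$ on the three
sublattices, subject only to $s_1+s_2+s_3=e_3$ \cite{KM}. This continuous family
contains the three collinear \emph{up-up-down} configurations. According to
\cite{CG}, the zero-point energy of the spin waves selects them, and the
interaction between spin waves keeps them stable when $h$ is varied.

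To state the prediction, let $\gamma(k)=\frac13\sum_{j=1}^3e^{ik\cdot\delta_j}$,
where the $\delta_j$ are three lattice unit vectors with sum zero. Put
$g=|\gamma|^2$ and $r=\operatorname{Re}\gamma^3$. For almost every $k$ the
polynomial
\[
P(\omega)=(1-\omega)^2(1+\omega)-g(3-\omega)+2r
\]
has two positive roots and one negative root $-\nu$. Writing $\av{\cdot}_k$ for
the average over the Brillouin zone, define
\begin{equation}\label{tpm}
t_-=3\Big\langle\frac{g\nu-3(g-r)}{P'(-\nu)}\Big\rangle_k,\qquad
t_+=3\Big\langle\frac{g\nu+(g-r)}{P'(-\nu)}\Big\rangle_k .
\end{equation}
Since $g>r$ and $P'(-\nu)>0$ almost everywhere, $t_-<t_+$. The values found in
the physics literature are $t_-\approx-0.25$ and $t_+\approx0.65$
\cite{CG,ACS}; we shall not use them. The prediction is
\begin{equation}\label{CG}
\boxed{\ m=\frac S3\quad\text{for}\quad 3S+t_-+o(1)<h<3S+t_++o(1).\ }
\end{equation}

We know of no earlier proof that \eqref{ham} has this plateau for any $S$.
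Plateaus near an Ising limit follow from quantum Pirogov--Sinai theory
\cite{BKU,DFF}. That theory and the stability theorems of \cite{Ya,BHM,NSY2}
start from a reference model with a gap. Here neither the classical model nor
its harmonic approximation has one. Yin and Lucas \cite{YL} obtain symmetry
breaking without a gap, for quantum perturbations of classical models with a
Peierls condition. Biskup, Chayes and Starr \cite{BCS} prove order by disorder
for reflection positive models of large spin, at temperatures where the
selection is thermal. Deleporte \cite{De} proves selection by zero-point energy
for a fixed finite number of spins.

The difficulty in \eqref{CG} is the equality sign. An expansion of $m$ in powers
of $1/S$, even to all orders, would not give it. Moreover, the expected gap is
of order $1$, while the spin waves have bandwidth $S$ and the interaction has
norm $S^2$ per site. The soft spin waves have energy of order $S|k|^2+1$, so the
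system has a healing length $\sqrt S$.

Our starting point is the double localization by which Brietzke and Solovej
\cite{BS}, building on \cite{CLY,LS}, obtained the Lee--Huang--Yang energy of a
Bose gas with a soft potential. They use sliding boxes shorter than the healing
length for a priori control. On boxes longer than the healing length they then
complete squares in operators that are only approximately bosonic. We follow
this plan, but complete the squares to arbitrary order in $1/S$. This brings the
Hamiltonian so close to one with product ground states that a convergent
iteration removes the remaining error.

Our main result is:
\begin{thm}\label{main}
For every $\epsilon>0$ there is an $S_0$ such that, for all $S\ge S_0$, every
ground state of \eqref{ham} with $h=3S+t$ satisfies
\[
\begin{cases}
m<S/3&\text{if }t\le t_--\epsilon,\\
m=S/3&\text{if }t_-+\epsilon\le t\le t_+-\epsilon,\\
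m>S/3&\text{if }t\ge t_++\epsilon.
\end{cases}
\]
\end{thm}

\noindent{\it Remark on the order of limits:} The volume is infinite and $S$ is
fixed. Both integer and half-integer spins are covered. We do not estimate
$S_0$, and the theorem says nothing about small spins such as $S=\frac12$.

\section{Energy Densities and Product States}

Fix $t\in(t_-,t_+)$ and let $h=3S+t$. Let $\Lambda$ be the one of the three
sublattices that contains $0$. Every elementary triangle $\Delta$ contains
exactly one $c\in\Lambda$. Put
\begin{equation}\label{HD}
H_\Delta=\frac14\Big|\sum_{x\in\Delta}\bS_x-\frac h3e_3\Big|^2,\qquad
H_c=\sum_{\Delta\ni c}H_\Delta .
\end{equation}
Then $H=\sum_cH_c$ up to a constant. We fix a triangle $\Delta_0\ni0$ and call
$\Delta_c=\Delta_0+c$ the \emph{cell} of $c$. The cells partition the lattice.

Let $\tau_x$ denote translation, and let $\fA_R$ be the algebra of observables
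within graph distance $R$ of $0$. We write $X\cong Y$ if $X$ and $Y$ have the
same expectation in every translation invariant state. An observable is
\emph{neutral} if it commutes with $\sum_xS_x^3$. It has \emph{scale} $R$ if its
distance from $\fA_{sR}$ is at most $e^{-s}$ for all $s\ge1$. Local
approximations will be taken by normalized partial traces. This loses at most a
factor $2$ and preserves positivity and neutrality.

If $k\in\fA_R$ is neutral and $k^*=-k$, the derivation
$[\sum_x\tau_xk,\,\cdot\,]$ generates a flow. A finite composition of time-one
maps of such flows will be called a \emph{dressing}. Dressings commute with
translations, so they preserve $\cong$. They also preserve the magnetization,
because $[\sum_x\tau_xk,S_0^3]\cong[k,\sum_xS_x^3]=0$. We use the
Lieb--Robinson bound \cite{LR,NSY1} in the following form. For $X\in\fA_{R'}$,
restricting the generator to $|x|\le R'+sR$ changes the time-one image of $X$ by
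at most
\begin{equation}\label{LR}
C\|X\|(R'+R)^2\exp\big(CR^2\|k\|-cs\big).
\end{equation}

Let $\sigma^i_x=\pm1$, $i=1,2,3$, be the three up-up-down patterns, and let
$\Omega_i$ be the product vector with $S^3_x=\sigma^i_xS$. Let $Q_R\in\fA_R$
project onto the orthogonal complement of the restrictions of
$\Omega_1,\Omega_2,\Omega_3$. Then $Q_R\le\sum_{|x|\le R}\tau_xQ_1$. Most of the
paper is spent on the following result, which is proved in
Section~\ref{sec:proof}.

\begin{thm}[Dressed energy density]\label{dressed}
Let $S$ be sufficiently large and $\kappa=S^{30}$. There are a dressing
$\alpha$, a number $e$, and neutral self-adjoint $G\in\fA_\kappa$ and $v$ such
that $v$ has scale $\kappa$ and
\begin{equation}\label{form}
\alpha(H_0)\cong e+G+v,\quad G=Q_\kappa GQ_\kappa,\quad
\kappa^{-1}Q_1\le G\le\kappa,\quad\|v\|\le\kappa^{-10^4}.
\end{equation}
There are also translation invariant states $\rho_\pm$ with magnetization
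$(S\pm\beta_\pm)/3$, where $\beta_\pm=S^{-1/4}(1+o(1))$, such that
$\rho_\pm(H_0)\le e+\beta_\pm(|t_\pm-t|+o(1))$.
\end{thm}

The next lemma removes $v$. Its proof is a Newton iteration of the kind used in
\cite{BHM}. We give it in full because we need a threshold that is polynomial in
$\kappa$.

\begin{lm}[Exact magnetization]\label{exact}
If \eqref{form} holds as in Theorem~\ref{dressed}, with $\kappa$ above a
universal constant, then every ground state has $m=S/3$.
\end{lm}
\begin{proof}
Put $R_0=\kappa^{100}$ and $R_{j+1}=R_j^{3/2}$. We construct dressings with
\[
\alpha_j(H_0)\cong e_j+G_j+v_j,\qquad G_j=G+g_1+\dots+g_j.
\]
Here $g_l=Q_{R_l}g_lQ_{R_l}\in\fA_{R_l}$, $\|g_l\|\le R_l^{-50}$, and $v_j$ has
scale $R_j$ and norm at most $R_j^{-100}$. All these operators are neutral and
self-adjoint. The case $j=0$ is given. Assume the claim for $j$ and write
$R=R_j$.

On vectors that differ from $\Omega_i$ at finitely many sites, put
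$\bH=\sum_x\tau_xG_j$ and $\cN=\sum_x\tau_xQ_1$. Then $\bH\Omega_i=0$ and
$\bH\ge(2\kappa)^{-1}\cN$, while $\cN\ge1$ on $\Omega_i^\perp$.

Approximate $v_j$ in $\fA_{R^{1.1}-1}$, average over the three translations by
the sites of $\Delta_0$, and subtract a constant. This gives
$v'\in\fA_{R^{1.1}}$ with $\|v'\|\le2R^{-100}$ and expectation zero in all three
$\Omega_i$. After the same averaging and subtraction, $v_j$ differs from $v'$ by
at most $R^{-200}$. Let $\mathcal H_i$ consist of the vectors orthogonal to
$\Omega_i$ that agree with $\Omega_i$ beyond distance $R'=R^{1.3}$. Let
$\phi_i\in\mathcal H_i$ solve the compression to $\mathcal H_i$ of the equation
$\bH\phi_i=v'\Omega_i$.

To see that $\phi_i$ decays, let $\varrho$ be the largest distance from $0$ at
which an $S^3$-configuration differs from $\Omega_i$. On the range of
$\tau_xQ_{R_l}$, $\varrho$ is the sum of an operator commuting with $\tau_xg_l$
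and a diagonal operator between $0$ and $2R_l$. The same holds for $G$, with
$\kappa$ in place of $R_l$. Hence, with $b=R^{-1.1}$, the form
$e^{b\varrho}\bH e^{-b\varrho}-\bH$ is bounded by $Cb\kappa^4\cN\le\frac12\bH$.
It follows that $\|e^{b\varrho}\phi_i\|\le C\kappa R^{-100}$. Only the part of
$\phi_i$ with $\varrho\ge R'-2R$ can be mapped out of $\mathcal H_i$ by $\bH$.
Therefore $\|\bH\phi_i-v'\Omega_i\|\le R^{-200}$.

On the ball of radius $R'+3$, each $\phi_i$ is orthogonal to all three product
vectors. Define there $k=\sum_i(|\phi_i\rangle\langle\Omega_i|-\hc)$. It is
neutral and $k\Omega_i=\phi_i$. Let $\alpha'$ be its time-one map. By Taylor's
formula,
\[
\Big\|\alpha'(G_j+v_j)-G_j-v'-\Big[\sum_x\tau_xk,G_j\Big]\Big\|\le R^{-190}.
\]
Moreover $v'+[\sum_x\tau_xk,G_j]\cong u:=v'+[k,\bH]\in\fA_{R_{j+1}}$, where
$\|u\|\le R^{-90}$ and $\|u\Omega_i\|\le R^{-200}$. Put
$g_{j+1}=Q_{R_{j+1}}uQ_{R_{j+1}}$ and collect the remainders in $v_{j+1}$. Then
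$\|v_{j+1}\|\le R^{-150}$. Also, $v_{j+1}$ differs from $\alpha'(G_j+v_j)$ by an
element of $\fA_{R_{j+1}}$, so it has scale $R_{j+1}$ by \eqref{LR}. This
completes the induction.

If $\rho$ is a ground state, $\rho_j=\rho\circ\alpha_j^{-1}$ minimizes
$\alpha_j(H_0)$. Comparison with the equal mixture of the $\Omega_i$ gives
$\rho_j(Q_1)\le4\kappa R_j^{-100}$. Since $\rho_j$ has the same magnetization as
$\rho$, we get $|m-S/3|\le2S\rho_j(Q_1)$, which tends to zero as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume $\epsilon<(t_+-t_-)/2$. Theorem~\ref{dressed} and
Lemma~\ref{exact} give $m=S/3$ at $t_-+\epsilon$ and at $t_+-\epsilon$, and
hence in between by monotonicity.

Now fix $t\in(t_-,t_+)$ and let $t'=t_++\epsilon$. A ground state at $t'$
minimizes $\rho(H_0)-3(t'-t)m$. If $m\le S/3$, this is at least
$e-(t'-t)S-\|v\|$. In the state $\rho_+$ it is at most
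$e-(t'-t)S-\beta_+(\epsilon-o(1))$, which is smaller. Thus $m>S/3$ at $t'$ and
above. The state $\rho_-$ gives the remaining assertion in the same way.
\end{proof}

\noindent{\it Notation:} From now on $S$ is large. Constants $c,C>0$ do not
depend on $S$, and $X\lesssim Y$ means $X\le C(\ln S)^CY$. An error is
\emph{negligible} if it can be made smaller than $S^{-N}$ for any prescribed
$N$. For this purpose, Taylor series are truncated at an order depending on $N$.
Constants may depend on $t$ and $N$, but displayed powers of $S$ do not.

Section~\ref{sec:small} shows that a large deviation from the up-up-down
patterns is expensive. Section~\ref{sec:quad} constructs the spin wave
annihilators to arbitrary order. Section~\ref{sec:large} uses them to bound the
energy where the deviations are small. Section~\ref{sec:loc} joins the two
bounds, and Section~\ref{sec:proof} constructs the dressing. The calculations in
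Fourier space are in the Appendix.

\section{A Priori Bounds in the Small Box}\label{sec:small}

With $\eta=1/100$, our length scales and occupation thresholds are
\begin{gather*}
1\ll\ell_0=\lfloor S^{1/10}\rfloor\ll\sqrt S\ll\ell=S^{1/2+\eta},\\
n_0=\lceil\ln S\rceil^2\ll n_1=n_0^2\ll n_2=S^{1-\eta}.
\end{gather*}
A \emph{small box} $B$ is an $\ell_0\times\ell_0$ rhombus in $\Lambda$, and
$H_B=\sum_{c\in B}H_c$. Since $H_c\ge0$, sliding the box gives
\begin{equation}\label{slide}
\sum_cu_cH_c\ge\sum_B\Big(\min_{c\in B}u_c\Big)\ell_0^{-2}H_B
\qquad\text{for all weights }u_c\ge0.
\end{equation}

We use Bloch coherent states $|s\rangle$, where $s=(s_x)$ is a configuration of
unit vectors \cite{Li}. Let $\mathcal V\psi(s)=\langle s|\psi\rangle$, with the
measure normalized so that $\mathcal V$ is an isometry, and let
$\Op(f)=\mathcal V^*f\mathcal V$. Then $\Op(s_x)=\bS_x/(S+1)$, and
\begin{equation}\label{coh}
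\|(S+1)s_x^j\mathcal V-\mathcal VS_x^j\|^2\le S+1,\qquad
\|[S^j_x,\Op(f)]\|\le\operatorname{Lip}_{s_x}f .
\end{equation}
The first bound follows by summing the squared moduli of these operators over
$j$, which gives $(S+1)^2-S(S+1)$. The second follows from rotation covariance.
Cross terms between different sites vanish, so an affine function
$l(s)=b+\sum_xb_x\cdot s_x$ satisfies
\begin{equation}\label{coh2}
\Op(l^2)\le\Op(l)^2+(S+1)^{-1}\sum_x|b_x|^2 .
\end{equation}
With $l_\Delta(s)=\sum_{x\in\Delta}s_x-e_3$, this gives
\begin{equation}\label{plain}
H_\Delta\ge cS^2\Op(|l_\Delta|^2)-CS.
\end{equation}

Let $s(c)\in\mathbb R^9$ be the restriction of $s$ to $\Delta_c$. Let
$\bar s(c)$ be its average over the small box with first corner $c$. Let
$\delta(\cdot)$ be the distance in $\mathbb R^9$ to the three up-up-down
triples. If two triangles share an edge, $l_\Delta-l_{\Delta'}$ is the
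difference of their unshared spins. Thus the $l_\Delta$ control the discrete
gradient of $c\mapsto s(c)$.

Write $H_B=\sum_aL_a^2$ as a sum of $18\ell_0^2$ squares according to
\eqref{HD}. Define a matrix $M(s)$, linear in $s$, by $[L_a,L_b]=M_{ba}(\bS)$.
It is Hermitian and antisymmetric, and has boundedly many non-zero entries in
each row. In Appendix~\ref{app:zero} we prove that
\begin{equation}\label{select}
\tfrac12\Tr|M(s)|\ge\ell_0^2\big(w_0+c\,\delta(s(0))^2\big)-C\ell_0
\qquad\text{if all }l_\Delta(s)=0 .
\end{equation}
Here $Sw_0$ is the harmonic zero-point energy per cell of an up-up-down
configuration, see \eqref{w0}.

The next lemma is a quantitative Melin inequality, cf.\ \cite{Me,De}. As in the
Bogolubov bound of \cite{LS,BS}, only commutators are needed, and the constant
modes of the box are treated separately.

\begin{lm}[Energy in a small box]\label{box}
If $B$ has first corner $0$, then
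\[
\ell_0^{-2}H_B\ge Sw_0-\frac{CS}{\ell_0}
+c\Op\Big(S^2\sum_{\Delta\ni0}|l_\Delta(\bar s)|^2+S\,\delta(\bar s(0))^2\Big).
\]
\end{lm}
\begin{proof}
Let $\Pi$ be the rank $18$ projection in $\mathbb C^{18\ell_0^2}$ onto the
vectors that are independent of $c\in B$, and put
\[
J(s)=(1-\Pi)M(M^2+\ell_0^{-2})^{-1/2}(1-\Pi).
\]
Then $J$ is antisymmetric, $\Pi+J\le1$, and $\Tr JM\ge\Tr|M|-C\ell_0$. Its
entries are $C\ell_0$-Lipschitz in each $s_x$, since a Lipschitz function of a
Hermitian matrix is Lipschitz in Hilbert--Schmidt norm. Thus
\begin{align*}
H_B&\ge\sum_{a,b}L_a\big(\Pi_{ab}+\Op(J_{ab})\big)L_b\\
&=\sum_{a,b}\Pi_{ab}L_aL_b+\frac12\sum_{a,b}\Op(J_{ab})M_{ba}(\bS)
+\sum_{a,b}[L_a,\Op(J_{ab})]L_b .
\end{align*}
By \eqref{coh2}, the first sum is at least
$c\ell_0^2S^2\Op(\sum_{\Delta\ni0}|l_\Delta(\bar s)|^2)-CS$. By \eqref{coh}, the
second is $\frac S2\Op(\Tr JM)$ up to an error of norm $C\ell_0^2\sqrt S$. The
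expectation of the third is bounded in modulus by
$C\ell_0^4\av{H_B}^{1/2}\le\ell_0^{-1}\av{H_B}+C\ell_0^9$.

There is a triple $s^\circ$ of unit vectors with sum $e_3$ such that
$|s(0)-s^\circ|\le C|l_{\Delta_0}|^{1/2}$. Indeed, two of the three spins have a
sum of length between $1$ and $2$. Turning the third spin through an angle at
most $C|l_{\Delta_0}|^{1/2}$ makes the total a unit vector, and a common
rotation aligns it with $e_3$. Let $D$ be the sum of $|l_\Delta|^2$ over the
triangles in $H_B$, and extend $s^\circ$ periodically. On these triangles,
\[
|s_x-s_x^\circ|\le CD^{1/4}+C(\ell_0D)^{1/2}\le C(\ell_0^{-1}+\ell_0^3D).
\]
Since $\Tr|M|$ is Lipschitz in each spin, \eqref{select} gives, for all $s$,
\[
\tfrac12\Tr|M(s)|\ge\ell_0^2\big(w_0+c\,\delta(\bar s(0))^2\big)
-C\ell_0-C\ell_0^5D.
\]
By \eqref{plain}, $S\ell_0^5\Op(D)\le C\ell_0^{-1}H_B+CS\ell_0$. We collect the
terms and divide by $\ell_0^2(1+C/\ell_0)$.
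\end{proof}

\begin{lm}[Cost of a defect]\label{defect}
Let $\Delta$ be a triangle, and let $B_\Delta$ be the set of $c\in\Lambda$
within distance $10\sqrt S$ of it. Consider the span of the
$S^3$-configurations in which, for each $i$, some $x\in\Delta$ has
$S-\sigma^i_xS^3_x\ge n_2/2$. As a form on this span,
\[
\sum_{c\in B_\Delta}(H_c-Sw_0)\ge cS^{2-\eta}/\ln S .
\]
\end{lm}
\begin{proof}
We may assume $0\in\Delta$. We average two lower bounds. The first applies
\eqref{slide} and Lemma~\ref{box} to all of $B_\Delta$. The second uses
\eqref{plain} for $|c|\le10\ell_0$, and \eqref{slide} and Lemma~\ref{box} on the
rest. The boundary losses are at most $CS\ell_0\sqrt S$. The sum in the lemma is
therefore at least
\[
c\Op\Big(S^2\sum_{|c|\le10\ell_0}\sum_{\Delta'\ni c}|l_{\Delta'}(s)|^2
+\sum_{|c|\le8\sqrt S}\big(S^2|\nabla\bar s(c)|^2+S\delta(\bar s(c))^2\big)\Big)
-\frac{CS^2}{\ell_0}.
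\]
On an $R\times R$ square of $\mathbb Z^2$, any function satisfies
$\max|f-\operatorname{mean}f|^2\le C\ln R\sum|\nabla f|^2$. Apply this to $s(c)$
with $R=\ell_0$, and to $\delta(\bar s(c))$ with $R=\lceil\sqrt S\rceil$. The
symbol above is then at least $cS^2\delta(s|_\Delta)^2/\ln S$.

The function $\delta(s|_\Delta)^2=2\min_i\sum_{x\in\Delta}(1-\sigma_x^is_x^3)$
depends only on third components, so its quantization is diagonal in the
$S^3$-basis. In a basis vector, $s^3_x$ has mean $S^3_x/(S+1)$ and variance at
most $1/(S+1)$. By Chebyshev's inequality, the eigenvalues in question are at
least $cS^{-\eta}$. The lemma follows because $\eta<1/10$.
\end{proof}

\section{The Quadratic Hamiltonian and its Corrections}\label{sec:quad}

In this section and the next, $\sigma$ is one of the three patterns. Put
$n_x=S-\sigma_xS_x^3$ and $z_x=S_x^+/\sqrt{2S}$, so that
\begin{equation}\label{comm}
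[z_x,z_y^*]=\delta_{xy}\sigma_x(1-n_x/S),\qquad
\tfrac12\{z_x^*,z_x\}=\tfrac12+n_x-n_x^2/(2S).
\end{equation}
In the Holstein--Primakoff representation, $n_x=a_x^*a_x$ with bosons $a_x$. The
operator $z_x$ is $(1-n_x/2S)^{1/2}a_x$ on up sites and the adjoint of this on
down sites. With $z_\Delta=\sum_{x\in\Delta}z_x$ and
$L_\Delta=\sum_{x\in\Delta}\sigma_xn_x$, we have exactly
\begin{equation}\label{split}
H_\Delta=\frac S4\{z_\Delta^*,z_\Delta\}+\frac14\Big(L_\Delta+\frac t3\Big)^2 .
\end{equation}

We consider finite sums of expressions
$\sum f(x_1,\dots,x_j)X_1(x_1)\cdots X_j(x_j)$, whose factors we call
\emph{letters}. From now on, such an expression is said to be $O(\lambda)$ if
\begin{equation}\label{order}
\sum|f(x_1,\dots,x_j)|\big(1+S^{-1/2}\max_i|x_i|\big)^p\lesssim\lambda
\qquad\text{for every }p.
\end{equation}
The same notation is used for numbers, for $\Lambda$-periodic families of
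expressions centered at a site $x$, and for $\Lambda$-periodic kernels. If
$X=O(\lambda)$ and $Y=O(\lambda')$ are polynomials in the bosons, then
$[\sum_c\tau_cX,Y]=O(\lambda\lambda')$. Truncating coefficients at distance
$c\ell$ causes a negligible error.

\subsection{The Bogolubov Transformation}

Let $K_{xx}=3$, let $K_{xy}=1$ for neighbors, and let $K_{xy}=0$ otherwise.
Define
\begin{gather}
\Gamma=\tfrac12\sgn(\sigma K)\sigma,\qquad
w_0=\sum_{x\in\Delta_0}(K\Gamma)_{xx},\label{w0}\\
V_{xy}=\sigma_x\sigma_yK_{xy}\Gamma_{xy}
+\delta_{xy}\big(t\sigma_x-(K\Gamma)_{xx}\big),\qquad K_S=K+V/S.\label{V}
\end{gather}
The matrix $V$ is the Hartree--Fock correction to the spin waves. The assumption
$t_-<t<t_+$ enters through the following lemma, which is proved in
Appendix~\ref{app:quad}.

\begin{lm}[The quadratic Hamiltonian]\label{quad}
There is a real positive $\Lambda$-periodic kernel $U$ with $U\sigma U=\sigma$
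such that $\omega=UK_SU$ is positive and commutes with $\sigma$. Denote the
components of $U^{-1}z$ by $\zeta_x$ on up sites and by $\zeta_x^*$ on down
sites. Put $\mu=\omega^{1/2}\zeta$ and $\eps=S\omega$.
\begin{itemize}
\item[(a)] The kernels $U^{\pm1}$, $\ln U$ and $\omega^{1/2}$ have absolute row
sums at most $C$, and are $O(1)$ after multiplication by $1+|x-y|$. Also,
$\omega^{-1/2}=O(\sqrt S)$.
\item[(b)] For $u\ge0$ and $p=0,\frac12,1$, we have
$\omega^pe^{-u\eps}=O((1+Su)^{-p}e^{-cu})$. The entries of $e^{-u\eps}$ are
bounded by $C(1+Su)^{-1}$.
\item[(c)] The entries of $\Gamma^S=U^2/2$ differ from those of $\Gamma$ by at
most $CS^{-1/2}$, and $\sum_{x\in\Delta}\sigma_x(\Gamma^S_{xx}-\frac12)=0$.
\item[(d)] Write $z_x=p_x+q_x^*$ with $p,q$ linear in $\zeta$. If a triangle has
up sites $1,2$ and down site $3$, then $p_1+p_2$, $p_3$, $q_1-q_2$ and
$2q_1+q_3$ are $O(1)$ combinations of the $\mu_x$.
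\item[(e)] There is a real symmetric kernel $\pi=O(1)$ commuting with $\sigma$
such that $(1-\pi)\omega^{-1/2}=O(S^{\eta/8})$ and the entries of $\pi^2$ are
bounded by $CS^{-\eta/4}$.
\item[(f)] On $\Lambda$-periodic functions, $\eps$ has an eigenvalue
$t-t_-+o(1)$ on the up sites and the eigenvalue $t_+-t+o(1)$ on the down sites.
\end{itemize}
\end{lm}

We call $z,\zeta,a$ and their adjoints \emph{soft} letters, and $\mu,\mu^*$
\emph{hard} letters. A hard letter may always be expanded in soft ones. The
\emph{cut-off} letters are $a_x^\flat=a_x\one(n_x\le n_1)$ and their adjoints. A
\emph{simple word} is a product with at most one hard letter. If it has $k$ soft
letters, its \emph{height} is $(k-1)_+$. An expression has \emph{size} $\lambda$
if it is a sum of terms of the following kind: products of two simple words of
total height $j$, with coefficients $O(\lambda n_2^{-j/2})$.

We shall multiply the energy density by slowly varying weights, so we must
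record how far its terms are moved. We write $X\simeq Y$ if
\begin{equation}\label{transport}
X-Y=\sum_{y\in\Lambda}(\tau_y-1)j_y ,
\end{equation}
where $\sum_y|y|j_y$, with absolute values on all coefficients, is the sum of an
expression of size $\sqrt S$ and an $O(S)$ expression in products of one hard
and one soft letter.

\begin{lm}[Extraction of the quadratic part]\label{extract}
Put $F_\Delta=\sum_{x,y\in\Delta}\sigma_x\sigma_y\Gamma^S_{xy}\{z_x^*,z_y\}$.
Then
\[
H_0\simeq e'+S\sum_{x\in\Delta_0}\mu_x^*\mu_x
+\frac14\sum_{\Delta\ni0}(L_\Delta^2-F_\Delta)+R',
\]
where $e'=Sw_0+O(\sqrt S)$, and $R'$ is $O(S^{-1/2})$ and has size $S^{-\eta}$.
\end{lm}
\begin{proof}
By Lemma~\ref{quad}, $z_\Delta$, $Kz$ and $K_Sz$ are $O(1)$ combinations of hard
letters. We rearrange the first term of \eqref{split} according to
\[
\tfrac12\sum_\Delta\{z_\Delta^*,z_\Delta\}=\sum_x\{(Kz)^*_x,z_x\},\qquad
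\sum_x\{(K_Sz)_x^*,z_x\}=\sum_x\{(\omega\zeta)^*_x,\zeta_x\}
=\sum_x\{\mu_x^*,\mu_x\},
\]
taking real parts of the summands. Each step moves products of a hard and a soft
letter through a kernel of finite range, through $U$, or through $\omega^{1/2}$.
By Lemma~\ref{quad}(a), this is allowed in \eqref{transport}. By \eqref{comm},
\[
\frac S2\sum_{x\in\Delta_0}[\mu_x,\mu_x^*]\simeq
\sum_{x\in\Delta_0}(K_S\Gamma^S)_{xx}(S-n_x).
\]
Apart from constants and $O(S^{-1/2})$ quadratic terms, what remains is
\[
\frac14\sum_{\Delta\ni0}F_\Delta+\sum_{x\in\Delta_0}\Big(
\big(t\sigma_x-(K\Gamma)_{xx}\big)n_x-\tfrac12\{(Vz)_x^*,z_x\}\Big).
\]
By \eqref{V}, \eqref{comm} and Lemma~\ref{quad}(c), this cancels after
translations of bounded length. The remainders are constants, $O(S^{-1/2})$
quadratic terms, and terms $O(S^{-1})n_x^2$.
\end{proof}

\subsection{Corrections to All Orders}

The \emph{bosonic expansion} of an expression is obtained by replacing each $z$
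by its Taylor polynomial in $1/S$. In this subsection we work with these
polynomials on Fock space. Let $\xi$ be the leading term of $\zeta$. The $\xi_x$
satisfy the canonical commutation relations, and $\Gamma^S$ is the symmetrized
covariance of the leading terms of the $z_x$ in their vacuum.

A polynomial that is normal ordered in $\xi$ has a constant, a creation, an
annihilation and a \emph{mixed} part. Let $\cre X$ be the sum of the first two.
A monomial is \emph{hard} if it contains $\omega^{1/2}\xi$ or its adjoint. By
Lemma~\ref{quad}(c),
\begin{equation}\label{Ldec}
L_\Delta=L'_\Delta+A^0_\Delta+A^{0*}_\Delta,
\end{equation}
where $L'_\Delta$ is of type $\xi^*\xi$ and
\[
A^0_\Delta=q_1p_1+q_2p_2-q_3p_3=q_1(p_1+p_2)+p_2(q_2-q_1)-q_3p_3,
\]
with $\xi$ in place of $\zeta$. By Lemma~\ref{quad}(d), $A^0_\Delta$ is an
$O(1)$ sum of hard monomials.

\begin{lm}[Normal form]\label{normal}
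There are neutral creation polynomials $T_1,\dots,T_J=O(S^{-1/2})$ with the
following properties. Let $\Phi$ be the composition of the truncated
exponentials of $[\sum_c\tau_c(T_j-T_j^*),\,\cdot\,]$, and put
$[X]=\Phi^{-1}(\cre\Phi X)$. Up to translations of terms and negligible errors,
\begin{equation}\label{nf}
\Phi(H_0)=e+\sum_{x\in\Delta_0}\xi_x^*(\eps\xi)_x+W+W',\qquad
e=Sw_0+O(\sqrt S).
\end{equation}
Here $W=O(1)$ and $W'=O(S^{-1/2})$ are mixed, and every monomial of $W$ is hard
or of type $\xi^*\xi^*\xi\xi$. Moreover,
\begin{equation}\label{mu}
[\mu]=w+S^{-1}\omega^{-1/2}u,\qquad u=O(S^{-1/2}),
\end{equation}
where $w=O(S^{-1})$ consists of words with one $\mu^*$ and zero or two
$\zeta^*$. If the $\zeta^*$ are treated as commuting variables and $A^0$ is read
with $\zeta$ in place of $\xi$, then
\begin{equation}\label{cancel}
S\sum_x\mu_x^*w_x+\frac14\sum_\Delta(A^{0*}_\Delta)^2=0 .
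\end{equation}
\end{lm}
\begin{proof}
By Wick's theorem, $L_\Delta^2-F_\Delta$ is the normal ordered square of
\eqref{Ldec}, up to a constant and $O(S^{-1})$. Also $\zeta-\xi=O(S^{-1})$.
Lemma~\ref{extract} therefore shows that $H_0$ has the form \eqref{nf} with an
additional term $F'+F''+\hc$ Here $F'$ and $F''$ are creation polynomials with
\begin{equation}\label{ind}
F'=O(\lambda),\qquad F''=O(\lambda\sqrt S)\text{ hard},
\end{equation}
and $\lambda=S^{-1/2}$. We show that one conjugation replaces $\lambda$ by
$\lambda S^{-1/2}$.

Let $\cE=[\sum_x\xi^*_x(\eps\xi)_x,\,\cdot\,]$. On a creation polynomial,
$e^{-s\cE}$ applies $e^{-s\eps}$ to each letter. Put
$T=\int_0^\infty e^{-s\cE}(F'+F'')\,ds$. By Lemma~\ref{quad}(b), one factor
$\omega^{1/2}$ in this integral gains $S^{-1/2}$, and two such factors gain
$S^{-1}$. Contracting two letters of $T$ with an $O(1)$ polynomial also gains
$S^{-1}$. To see this, in the sum over relative translations we bound one of the
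two kernels by its largest entry and the other by its row sum. Consequently:
\begin{itemize}
\item $T=O(\lambda)$;
\item contracting $T$ with $\omega^{1/2}\xi$ gives $O(\lambda S^{-1/2})$;
\item contracting at least two letters of $T$ with an $O(1)$ polynomial gives
$O(\lambda S^{-1/2})$.
\end{itemize}
The commutator of $\sum_c\tau_c(T-T^*)$ with the quadratic term cancels
$F'+F''+\hc$ All other new terms are $O(\lambda)$. Those not already
$O(\lambda S^{-1/2})$ are single commutators with $W$ or with $F'+F''+\hc$ A
creation monomial in such a commutator arises from at least two contractions, or
from one contraction of $T$ with a hard monomial of $W$. In the second case,
either the hard letter is contracted or the result is hard and $O(\lambda)$.
This gives \eqref{ind} with $\lambda S^{-1/2}$. Finitely many steps prove
\eqref{nf}.

For \eqref{mu}, let $y$ be the creation part of the $1/S$ term of $\zeta-\xi$.
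It has degrees one and three. In the first step, summed over translations,
\[
F''=\sum_x\xi_x^*(\eps y)_x+F_A,\qquad
F_A=\frac14\sum_\Delta(A_\Delta^{0*})^2 .
\]
Let $T''=\cE^{-1}F''$ and $\partial_x=[\xi_x,\,\cdot\,]$. By
Lemma~\ref{quad}(b), $\eps\partial T''=O(1)$. The same operation applied to the
rest of $T_1$, or to a later $T_j$, gives $O(S^{-1/2})$. Expanding $\Phi^{\pm1}$,
we get
\[
\eps[\zeta]=\eps(y-\partial T'')+O(S^{-1/2}).
\]
Put $w=\omega^{1/2}(y-\partial T'')$. Then \eqref{cancel} is the equation
$\cE T''=F''$. Differentiating that equation gives
\[
\big((\eps+\cE)(y-\partial T'')\big)_x
=\cE y_x-\sum_{x'}(\eps\xi)^*_{x'}\partial_xy_{x'}-\partial_xF_A .
\]
Every term on the right is $O(1)$ and carries two factors $\omega^{1/2}$. At
least one of them acts on a letter rather than on the index $x$. We keep that
one as a hard letter. In $\omega^{1/2}\int_0^\infty e^{-s(\eps+\cE)}ds$ there
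are then two further factors $\omega^{1/2}$, so $w=O(S^{-1})$ in the stated
form. Replacing $\xi$ by $\zeta$ in $w$ changes it by $O(S^{-2})$, which we
include in $u$.
\end{proof}

\section{Estimates on the Large Box}\label{sec:large}

In this section, inequalities are between forms on vectors $\psi$ with
$n_x\le n_2$ for all $x$, and they hold up to negligible errors. At the end we
truncate all kernels, so that this condition is needed only for $|x|\le\ell$.

Let $X^\flat$ be the bosonic expansion of $X$ with each $a$ replaced by
$a^\flat$. If $X=O(\lambda)$, then $\|X^\flat\|\lesssim\lambda$. With $w,u$ from
\eqref{mu}, put
\[
w'=S^{-1}\omega^{-1/2}u^\flat,\quad \hat\mu=\mu-w-w',\quad
\tilde\mu=\mu-w^\flat-w',\quad\tilde\zeta=\omega^{-1/2}\tilde\mu .
\]
Thus $\tilde\mu-\mu=O(S^{-1})$ and $\tilde\zeta-\zeta=O(S^{-1/2})$, and both
contain only cut-off letters. Errors will be measured by
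\begin{equation}\label{gain}
\cG_c=\sum_{x\in\Delta_c}\big(S\tilde\mu_x^*\tilde\mu_x+n_x\one(n_x>n_0)\big).
\end{equation}
The symbol $\oG$ stands for any sum $\sum_cf(c)\cG_c$ with $0\le f=O(1)$. By
Lemma~\ref{quad}(a), $\tilde\zeta_0^*\tilde\zeta_0$ is bounded by such an
average of the first terms in \eqref{gain}.

\begin{lm}[Control of large occupation numbers]\label{agmon}
We have $n_x\one(n_x>n_0)\le C\sum_y|U_{xy}|\tilde\zeta_y^*\tilde\zeta_y$.
\end{lm}
\begin{proof}
By \eqref{comm}, a vector $\phi$ with $n_x\le n_2$ satisfies
$\av{\phi,n_x\phi}\le C\|\phi\|^2+C\sum_y|U_{xy}|\|\tilde\zeta_y\phi\|^2$. Take
$\phi=f(n_x)\psi$, where $f$ rises linearly from $0$ at $j$ to $1$ at
$j+\sqrt{n_0}$, and $n_0/2\le j\le n_0$. The commutator $[\tilde\zeta_y,f(n_x)]$
has norm at most $C$ and vanishes when $n_x<j-C$. For
$b(j)=\av{n_x\one(n_x\ge j)}$ we obtain
\[
b(j+\sqrt{n_0})\le C\sum_y|U_{xy}|\|\tilde\zeta_y\psi\|^2
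+Cn_0^{-1}b(j-\sqrt{n_0}).
\]
After $\lfloor\sqrt{n_0}/5\rfloor$ iterations, the last term is negligible.
\end{proof}

\begin{lm}[Cutting off a word]\label{cut}
Let $Y$ be an $O(1)$ sum of simple words of height $j$, and let $X$ have size
$\lambda$. Then
\[
\|(Y-Y^\flat)\psi\|^2\lesssim n_2^j\av{\oG},\qquad
|\av{X-X^\flat}|\lesssim\lambda\av{\oG}.
\]
\end{lm}
\begin{proof}
We expand the soft letters $\zeta$ in terms of $z$ and consider one word with $k$
soft letters. Suppose it is $Y_1\mu^\#Y_2$, where $\mu^\#$ is a hard letter. The
difference from its cut-off version is
\begin{equation}\label{three}
(Y_1Y_2-Y_1^\flat Y_2^\flat)\mu^\#
+\big(Y_1[\mu^\#,Y_2]-Y_1^\flat[\mu^\#,Y_2^\flat]\big)
+Y_1^\flat\big(\mu^\#-(\mu^\#)^\flat\big)Y_2^\flat .
\end{equation}
The operator $z_x-z_x^\flat$ is negligible unless $n_x\ge n_1-C$, and is bounded
by $C\sqrt{n_x}$ there. This deals with the last term.

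The first two terms vanish if $k=0$. Otherwise, let $f(n)=n^{k/2}\varphi(n/n_1)$,
where $\varphi$ rises linearly from $0$ at $\frac14$ to $1$ at $\frac12$. Each of
the first two brackets, applied to a vector $\phi$, has norm
$\lesssim\sum_x\|f(n_x)\phi\|$. Here $x$ runs over the sites of the soft letters.
We have
\[
\|f(n_x)\psi\|^2+\|[\mu^\#,f(n_x)]\psi\|^2
\lesssim n_2^{k-1}\av{n_x\one(n_x>n_0)}.
\]
Commuting $f$ through $\mu^\#$, using $\|[\mu,\mu^*]\|\le C$, and commuting back
gives
\[
\|f(n_x)\mu^\#\psi\|^2\lesssim n_2^k\|\tilde\mu\psi\|^2
+n_2^{k-1}\av{n_x\one(n_x>n_0)}.
\]
Since $n_2\le S$, this proves the first bound. A word without a hard letter is
treated like the second term of \eqref{three}.

We have in fact written $(Y-Y^\flat)\psi$ as an $O(1)$ sum of vectors, each of
which satisfies the bound and lies in the range of some $\one(n_x>n_0)$. For a
product $Y'^*Y$ of simple words, write
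\[
Y'^*Y-(Y'^\flat)^*Y^\flat=(Y'-Y'^\flat)^*(Y-Y^\flat)
+(Y'^\flat)^*(Y-Y^\flat)+(Y'-Y'^\flat)^*Y^\flat .
\]
The ranges just mentioned may be taken with $n_1/4$ in place of $n_0$. In the
last two terms we can therefore use
$\|\one(n_x>n_1/4)Y^\flat\psi\|^2\lesssim\av{\one(n_x>n_0)}$. The second bound
follows from the Schwarz inequality.
\end{proof}

\begin{thm}[Lower bound for small deviations]\label{large}
There are operators $j_y$, $|y|\le\ell$, supported within distance $\ell$ of
$0$, such that, on unit vectors with $n_x\le n_2$ for $|x|\le\ell$,
\begin{gather}
H_0\ge e+S^{-\eta/8}\cG_0+\sum_y(\tau_y-1)j_y-\text{negligible},\label{fine}\\
\sum_y|y|\,|\av{j_y}|\lesssim\sqrt S\av{\oG}+S .\label{current}
\end{gather}
\end{thm}
\begin{proof}
The operators $j_y$ in \eqref{transport} satisfy \eqref{current}. For terms of
size $\sqrt S$, this is Lemma~\ref{cut}. In a product of a hard and a soft
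letter, we move $\mu$ to the right or $\mu^*$ to the left. This costs a bounded
commutator and leaves a term $\lesssim S^{-1/2}(\oG+1)$. We call an expression
\emph{small} if it has size $S^{-\eta/4}$.

\medskip\noindent{\it Step 1: The quartic term.}
We omit the index $\Delta$. Let $L^0$ be obtained from $L'$ in \eqref{Ldec} by
replacing $\xi$ with $\pi\xi$. By Lemma~\ref{quad}(e), the bosonic operator $L$
equals $L^0+A+A^*$. Here $A=O(S^{\eta/8})$, every term of $A$ is a letter
followed by $\omega^{1/2}\xi$, and the annihilation part of $A$ is $A^0$. Now read
$A$ with $\zeta$ in place of $\xi$, and put $Z=L+A-A^*$. Then
\[
L^2=Z^*Z-[L,A-A^*]+(A-A^*)^2 .
\]
We normal order the last two terms. By \eqref{comm}, the result differs from the
bosonic one by terms with a factor $n_x/S$, and these are small. For bosons we
have $Z=L^0+2A$ and
${:}L^2{:}={:}Z^*Z{:}+{:}(A-A^*)^2{:}$. Hence
\begin{equation}\label{quartic}
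L^2-F=Z^*Z+\big((A^{0*})^2+\hc\big)+B+\text{constant}+\text{small},
\end{equation}
where $B$ is the mixed part of ${:}(A-A^*)^2{:}$ minus the single contractions
of $Z^*Z$. Every word of $B$ begins with a creation letter and ends with an
annihilation letter. The contraction of $L^0$ with itself is
$O(S^{-\eta/4})\zeta^*\zeta$, by Lemma~\ref{quad}(e). The other terms are
$O(S^{\eta/4})$. They are quadratic with at least one hard letter, or quartic
with two. We order them so that a hard letter stands at one end.

Let $\tilde B$ be obtained by replacing the two end letters by their versions
with a tilde, and let $\tilde Z=Z-[Z]^\flat$. Since $[Z]=O(S^{\eta/8-1/2})$, both
$B-\tilde B$ and $Z^*Z-\tilde Z^*\tilde Z$ are small. Up to taking adjoints, each
term of $\tilde B$ of the second kind is $(Y\tilde\zeta)^*\tilde\mu$, where
$Y\tilde\zeta$ consists of simple words of height at most one. Write
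\[
Y\tilde\zeta=(Y\tilde\zeta-Y^\flat\tilde\zeta^\flat)
+Y^\flat(\tilde\zeta^\flat-\tilde\zeta)+Y^\flat\tilde\zeta .
\]
Lemma~\ref{cut} gives $\|Y\tilde\zeta\psi\|^2\lesssim n_2\av{\oG}$. Thus
\begin{equation}\label{B}
|\av{\tilde B}|\lesssim\big(S^{-\eta/4}+S^{\eta/4}(n_2/S)^{1/2}\big)\av{\oG}
\lesssim S^{-\eta/4}\av{\oG}.
\end{equation}

\noindent{\it Step 2: The quadratic term.}
We expand
\[
S\mu^*\mu=S\hat\mu^*\hat\mu+S(\mu^*w+\mu^*w'+\hc)-S(w+w')^*(w+w').
\]
The last term is small because $w$ has height at most one. Summed over
$\Delta_0$, we have $S\mu^*w'\simeq\zeta^*u^\flat$, which is also small.

The term $S\mu^*w$ is combined with $\frac14\sum_\Delta(A_\Delta^{0*})^2$. Their
words consist of two hard and at most two soft creation letters, with $O(1)$
coefficients. By \eqref{comm}, changing the order of these letters produces only
small terms. In particular, the words have size $1$. We symmetrize over the
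order and translate each word so that its first letter is in $\Delta_0$. If that
letter is hard, we expand it in $\zeta^*$ and translate again. The second
translation concerns words of size $\sqrt{n_2}$, so it is allowed in
\eqref{transport} by Lemma~\ref{quad}(a). The resulting coefficients in
$\zeta^*$ are those of the commutative polynomial \eqref{cancel}, and they
vanish.

Together with Lemma~\ref{extract} and \eqref{quartic}, this gives
\begin{equation}\label{sharp}
H_0\simeq e''+H^\sharp+R,\qquad
H^\sharp=S\sum_{x\in\Delta_0}\hat\mu_x^*\hat\mu_x
+\frac14\sum_{\Delta\ni0}(\tilde Z_\Delta^*\tilde Z_\Delta+\tilde B_\Delta),
\end{equation}
where $e''$ is a constant and $R$ is small.

\medskip\noindent{\it Step 3: The remainder.}
Take the bosonic expansion of Steps 1 and 2, with all cut-offs removed. Then
$\hat\mu$, $\tilde\mu$, $\tilde\zeta$ and $\tilde Z$ have the form $X-[X]$. Every
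normal ordered monomial of their images under $\Phi$ ends with an annihilator.
So $\Phi(H^\sharp)$ is mixed. By \eqref{nf}, up to translations of terms,
$\Phi(R)$ is $e-e''$ plus a mixed $O(S^{-\eta/4})$ polynomial.

Moreover, $\Phi(\tilde\zeta)=\xi+O(S^{-1/2})\xi$, and we can solve this for $\xi$
by a truncated Neumann series. Applying $\Phi^{-1}$, we obtain an identity
between bosonic polynomials,
\begin{equation}\label{rem}
R=e-e''+\sum_{x,y}\tilde\zeta_x^*X_{xy}\tilde\zeta_y+\sum_y(\tau_y-1)j'_y ,
\end{equation}
in which every term is $O(S^{-\eta/4})$.

Now replace each $a$ in \eqref{rem} by $a^\flat$. Normal ordering a word in the
$a^\flat$ gives the same result as for the $a$, except on configurations where a
site of that word has $n_x>n_1/2$. Thus the identity survives with an error
$\lesssim S^{-\eta/4}\oG$. By Lemma~\ref{cut}, the same bound holds for
$R-R^\flat$ and for the cut-off version of the first sum in \eqref{rem}. The
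operators $(j'_y)^\flat$ satisfy \eqref{current}.

\medskip\noindent{\it Step 4: Conclusion.}
By Lemma~\ref{cut}, $S\|(\hat\mu-\tilde\mu)\psi\|^2\lesssim S^{-\eta}\av{\oG}$. We
drop $\tilde Z^*\tilde Z$ in \eqref{sharp} and use \eqref{B} and Step 3. Up to
terms $\sum_y(\tau_y-1)j_y$ satisfying \eqref{current},
\[
H_0\ge e+\frac S2\sum_{x\in\Delta_0}\tilde\mu_x^*\tilde\mu_x-S^{-\eta/4}\oG .
\]
By Lemma~\ref{agmon}, $\cG_0$ is bounded by an $O(1)$ average of the
$S\tilde\mu_x^*\tilde\mu_x$. Translating the terms of these averages to the cell
$0$ is also consistent with \eqref{current}. This proves \eqref{fine}.
\end{proof}

The constructions for the three patterns can be taken to be translates of each
other. They give the same $e$ up to a negligible error. We write $\cG^i_c$ for
\eqref{gain} with the pattern $\sigma^i$.

\section{Localization of the Total Energy}\label{sec:loc}

Choose non-negative functions $\chi_x^+,\chi_x^-,\chi_x^0$ of $S_x^3$, with
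Lipschitz constant $C/n_2$, whose squares sum to $1$. We require $\chi^\pm_x=1$
when $S\mp S_x^3\le n_2/2$, and $\chi_x^\pm=0$ when $S\mp S_x^3\ge n_2$. Put
$\chi_i=\prod_{|x|\le2S^4}\chi_x^{\sigma_x^i}$.

\begin{thm}[Positive energy density]\label{loc}
There is a neutral $G'\in\fA_{S^5}$ with $0\le G'\le S^{10}$ such that
$H_0\cong e+G'$ up to a negligible constant, and
\begin{equation}\label{coerc}
S^{10}G'\ge1-\sum_i\chi_i^2+\sum_i\chi_i\Big(\sum_{|c|\le S^4}\cG_c^i\Big)\chi_i .
\end{equation}
\end{thm}
\begin{proof}
A \emph{labeling} $p$ assigns $+$, $-$ or $0$ to each site, and
$\chi_p=\prod_x\chi_x^{p_x}$. Sums $\sum_p\chi_pX^p\chi_p$ will only be formed
when $X^p$ is local and depends on finitely many labels. The remaining sites
then drop out, so these sums are finite. The IMS formula gives
\begin{equation}\label{IMS}
H_c\ge\sum_p\chi_p(H_c-CS^{2\eta}I_c)\chi_p .
\end{equation}
Here $I_c$ is the indicator that $S-|S^3_x|>n_0$ at some site in the support of
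$H_c$.

Fix $p$. A triangle is a \emph{defect} unless its labels are $+,+,-$ in some
order. In a ball without defects, the labels follow one pattern $\sigma^i$. Let
$\varrho_c$ be the distance from $c$ to the nearest defect, and put
\[
\theta_c=\one(\varrho_c\ge10\ell)\min\{1,S^{-10}e^{\varrho_c/\ell}\}.
\]
For $|y|\le\ell$ we have $|\theta_{c+y}-\theta_c|\le C|y|\theta_c/\ell+CS^{-10}$.
The left side vanishes unless $c$ lies in $E=\{c:\varrho_c\le20\ell\ln S\}$.
Divide $\Lambda$ into rhombi of side $\lfloor\ell\rfloor$. In each rhombus that
contains a defect, \emph{select} the first one in a fixed order. Then $E$ is
covered by neighborhoods of the selected defects, each with $\lesssim\ell^2$
points. The following estimates are form inequalities on the range of $\chi_p$.

To $\theta_cH_c$ we apply Theorem~\ref{large}, with the pattern $i$ seen at $c$.
We then sum the last term of \eqref{fine} by parts. This produces
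$\sum_y(\theta_{c-y}-\theta_c)\tau_cj_y$, which vanishes for $c\notin E$. By
\eqref{current}, it is $\lesssim S^{-\eta}\theta_c\tau_c\oG+\sqrt S$ for
$c\in E$. The first of these errors is absorbed by the terms
$S^{-\eta/8}\theta_c\cG^i_c$.

For the error in \eqref{IMS}, note that the double commutators in the IMS
formula vanish unless some site has $S-|S^3_x|\ge n_2/2-1$. We may and do
therefore replace $n_0$ by $n_2/4$ in the definition of $I_c$. Then $I_c$ is at
most $C/n_2$ times the sum of $\cG^i_{c'}$ over the neighboring cells. So
$CS^{2\eta}\theta_cI_c$ is absorbed as well, apart from a bounded error on $E$.
The terms with weight $\theta$ thus contribute at least
\[
\theta_c\big(e+\tfrac12S^{-\eta/8}\cG_c^i\big)-S^{0.6}\one(c\in E)
-\text{negligible}
\]
for each $c$.

Next consider $(1-\theta_c)H_c$. The sets $B_\Delta$ of the selected defects have
overlap at most a constant $C_1$, and $\theta=0$ on them. We apply
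Lemma~\ref{defect} with weight $1/C_1$ to each of them. To the remaining weights
we apply \eqref{slide} and Lemma~\ref{box}, dropping the positive terms. These
weights vary by $C\ell_0/\ell$ over a small box, except near the boundaries of
the $B_\Delta$. Recall also that $e-Sw_0=O(\sqrt S)$. The total loss per selected
defect, including the loss on $E$ above and the rest of the error in
\eqref{IMS}, is
\[
\lesssim\ell^2\big(S/\ell_0+S\ell_0/\ell+S^{0.6}\big)+S\ell_0\sqrt S
\lesssim S^{1.9+2\eta}.
\]
The gain is $cS^{2-\eta}/\ln S$. Since $3\eta<1/10$, each selected defect leaves
a surplus of at least $1$.

Each inequality we have used involves only spins and labels within distance $S$
of one point. The difference of its two sides, placed between the $\chi_p$ and
summed over $p$, is therefore a non-negative local operator. Apart from these
differences, we have only moved terms between cells at distance at most $S$. The
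construction is periodic with the period of the rhombi, so these moves do not
change the expectation per cell in a translation invariant state.

Add the non-negative differences, the surplus and the terms
$\frac12S^{-\eta/8}\theta_c\cG^i_c$ belonging to one rhombus, and divide by its
number of cells. Average the result over translations by $|c|\le3S^4$, and call
it $G'$. The terms with weight $\theta$ and the surplus give \eqref{coerc}, since
the two averages cost at most $C\ell^2S^8$. The norm bound follows from
$\|z\|+\|a\|\le C\sqrt S$ and the explicit form of the terms. Finally, we
average over rotations about $e_3$ to make $G'$ neutral.
\end{proof}

\section{Proof of Theorem~\ref{dressed}}\label{sec:proof}

It remains to realize the normal form on the spin system. The Bogolubov
transformation taking $\xi$ to $a$ is the exponential of
$[\sum_c\tau_c(T_0-T_0^*),\,\cdot\,]$. Here $T_0$ is neutral and of type
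$a^*a^*$, with coefficients given by $\ln U$. Let $\Psi$ be $\Phi$ followed by
this transformation.

For $0\le j\le J$, express $T_j$ in terms of $a$, truncate it at distance $\ell$,
and put $k_j=\Pi(T_j-T_j^*)^\flat\Pi$. Here $\Pi$ projects onto $n_x\le n_1$ for
$x\in\Delta_0$. Let $\alpha$ be the dressing made from the $k_j$, in the same
order as in $\Psi$. The translates of $k_j$ by $\Lambda$ belong to the pattern
$\sigma$, and the other translates belong to the other two patterns.

By \eqref{LR}, when $\alpha^{\pm1}$ acts on $\fA_S$ we may restrict all
generators to $|x|\le S^4/2$. We do so in the next lemma, and write
$\alpha(X)=\mathcal UX\mathcal U^*$.

\begin{lm}[Action of the dressing]\label{tame}
Suppose that $n_x\le n_0$ on $\psi$ for $|x|\le S^4-2$, for one of the patterns.
Then the probability that $n_x>n_1/2$ at one of these sites is negligible in
$\mathcal U^{\pm1}\psi$. If $X\in\fA_2$ is a fixed polynomial in the letters
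$z,a$ and their adjoints, then
$\|(\alpha^{\pm1}(X)-(\Psi^{\pm1}X)^\flat)\psi\|$ is negligible.
\end{lm}
\begin{proof}
Let $\mathcal M=\sum_x(n_x+n_0)^{n_0}$, summed over these sites. A bounded change
of $n_x$ changes $(n_x+n_0)^{n_0}$ by at most $Cn_0(n_x+n_0)^{n_0-1}$. The matrix
elements of a cut-off letter of any pattern are at most $\sqrt{n_x+1}$. By
Lemma~\ref{quad}(a) and Young's inequality, the commutator of $\mathcal M$ with
$\sum_x\tau_xk_0$ is therefore bounded as a form by $Cn_0\mathcal M$. The same
holds for $j\ge1$, since the norms of the words in $k_j$ sum to less than $1$.

Gr\"onwall's inequality gives $\av{\mathcal M}\le CS^8(Cn_0)^{n_0}\|\psi\|^2$
along all the successive flows. Hence the probability in question is at most
$CS^8(Cn_0/n_1)^{n_0}$, which is negligible.

For one flow, let $\mathcal K$ be its generator, and let $X_s$ be the image of a
polynomial $X$ under the corresponding bosonic flow at time $1-s$. The
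derivative of $e^{s\mathcal K}X_s^\flat e^{-s\mathcal K}$ contains the difference
between $[\mathcal K,X_s^\flat]$ and the cut-off version of the bosonic
commutator. This difference has polynomially bounded norm. It is negligible on
configurations with all $n_x\le n_1/2$, where the generators of the other two
patterns vanish. By the first assertion, its contribution is negligible. We
integrate in $s$ and repeat for each flow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dressed}]
We first show that
\begin{equation}\label{Q1}
\alpha^{-1}(Q_1)\le S^{20}G'+\text{negligible}.
\end{equation}
Let $\Pi_i$ project onto the vectors allowed in Lemma~\ref{tame} for the pattern
$i$. Given a unit vector $\psi$, put $\psi_i=\Pi_i\chi_i\psi$. By \eqref{coerc}
and \eqref{gain},
\[
\Big\|\psi-\sum_i\psi_i\Big\|^2\le\Big\langle1-\sum_i\Pi_i\chi_i^2\Big\rangle
\le S^{10}\av{G'}.
\]
The same bound holds for $\|(1-\Pi_i)\chi_i\psi\|^2$. Since
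$\|\tilde\mu\|^2\le CS$, we obtain
$S\|\tilde\mu_x\psi_i\|^2\le CS^{12}\av{G'}$ for $|x|\le S$.

For each pattern, $Q_1\le\sum_{|x|\le1}a_x^*a_x$. By Lemma~\ref{tame},
$\alpha^{-1}(a_x)$ acts on $\psi_i$ as $(\Phi^{-1}\xi_x)^\flat$. In Step 3 of the
proof of Theorem~\ref{large} we saw that $\Phi^{-1}\xi_x$ is an $O(1)$ sum of
words ending in $\tilde\zeta$. Hence
$\|\alpha^{-1}(Q_1)\psi_i\|^2\lesssim S^{12}\av{G'}$ up to a negligible error.
This proves \eqref{Q1}.

By Lemma~\ref{tame} and \eqref{nf}, the expectation of $\alpha(H_0)$ in each
$\Omega_i$ is $e$, up to a negligible error. The equal mixture of the $\Omega_i$
is translation invariant. Theorem~\ref{loc} therefore shows that the
non-negative operator $\alpha(G')$ has negligible expectation in each
$\Omega_i$.

Let $G''\ge0$ be the approximation of $\alpha(G')$ in $\fA_\kappa$. The error is
negligible by \eqref{LR}. Positivity gives
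$\|G''\Omega_i\|^2\le S^{10}\av{\Omega_i,G''\Omega_i}$, so
$G''-Q_\kappa G''Q_\kappa$ is negligible. By \eqref{Q1}, we may choose a
negligible $b\ge0$ such that
\[
G=Q_\kappa(G''+b)Q_\kappa\ge S^{-20}Q_1 .
\]
The remainder $v$ is negligible and has scale $\kappa$ by \eqref{LR}. This proves
\eqref{form}.

For the last assertion, take one of the two periodic eigenvectors in
Lemma~\ref{quad}(f), with squared norm $\beta=S^{-1/4}$ per cell. Form the
product of the oscillator coherent states with these amplitudes. Truncate each
factor at $n_x\le n_0$ and normalize; this causes only negligible errors. The
magnetization per cell is $S-\beta$ for the eigenvector on the up sites, and
$S+\beta$ for the one on the down sites. By Lemma~\ref{tame} and \eqref{nf}, the
corresponding expectations of $\alpha(H_0)$ are
\[
e+\beta\big(|t_\mp-t|+o(1)\big)+O(\beta^2+\beta S^{-1/2}).
\]
Here we used that $\omega^{1/2}$ has an eigenvalue of order $S^{-1/2}$ on these
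vectors. Averaging over translations and composing with $\alpha$ gives
$\rho_\mp$.
\end{proof}

\appendix
\section{Appendix}
\numberwithin{equation}{section}

Under the Fourier transform on $\Lambda$, the kernel $K$ becomes $3\hat K$, where
\[
\hat K=\begin{pmatrix}1&\gamma&\bar\gamma\\ \bar\gamma&1&\gamma\\
\gamma&\bar\gamma&1\end{pmatrix},\qquad \sigma=\operatorname{diag}(1,1,-1),\qquad
d:=\det\hat K=1-3g+2r .
\]
We have $P(\omega)=\det(\hat K-\omega\sigma)$. The form
$\frac12\sum_\Delta|z_\Delta|^2$ of $K$ controls differences within each
sublattice. Hence $\hat K\ge c|k|^2$ on the Brillouin zone of $\Lambda$.

\subsection{The Zero-Point Energy}\label{app:zero}

We prove \eqref{select}. If all $l_\Delta$ vanish, $s$ is periodic, with
$s_1+s_2+s_3=e_3$. Making the box periodic changes at most $C\ell_0$ entries of
$M$. On the torus, $M=-i\mathcal C\Sigma\mathcal C^T$. Here $\mathcal C$ is the
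linearization of $(l_\Delta/2)$ on the tangent space, and $\Sigma$ is a quarter
turn in each tangent plane. The non-zero eigenvalues of $M$ are those of
$-i\Sigma\mathcal C^T\mathcal C$. In Fourier space,
$\mathcal C^T\mathcal C=\frac32\hat K_s$, where $\hat K_s$ is the compression of
$\hat K\otimes1_3$ to the six-dimensional tangent space.

The function $\Tr|M(k)|$ is Lipschitz in $k$, so Riemann sums converge with an
error $C/\ell_0$. Hence $|\frac12\Tr|M|-\ell_0^2w(s)|\le C\ell_0$, where
\[
w(s)=\frac34\Big\langle\sum_{j=1}^6|\lambda_j|\Big\rangle_k
\]
and the $\lambda_j$ are the eigenvalues of $i\Sigma\hat K_s$. For an up-up-down
triple, these are plus and minus the roots of $P$, and $w=w_0$. Put
$D(u)=\det(\hat K_s+u\Sigma)$, and let $D_0(u)=|P(iu)|^2$ be its up-up-down value.
Since $|D|^2=\prod_j(u^2+\lambda_j^2)$,
\begin{equation}\label{logdet}
w(s)-w_0=\frac3{4\pi}\Big\langle\int_{\mathbb R}
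\ln\frac{|D(u)|}{D_0(u)}\,du\Big\rangle_k .
\end{equation}

We compute $\operatorname{Re}D$ for three arbitrary unit vectors. Put
$x=s_2\cdot s_3$, $y=s_3\cdot s_1$ and $z=s_1\cdot s_2$. Let
$\Theta=1+2xyz-x^2-y^2-z^2$ be the Gram determinant, and let
$K'_{ab}=\hat K_{ab}\,s_a\cdot s_b$. We claim that
\begin{equation}\label{ReD}
\operatorname{Re}D=\det(u^2+\hat KK')+\big((1-g)^3-d\big)\Theta .
\end{equation}
Let $G_a$ be the inverse of $1+u\Sigma$ on the tangent plane at $s_a$, extended
by zero. Then
$D=(1+u^2)^3\det\big(1+(\oplus_aG_a)((\hat K-1)\otimes1_3)\big)$. All exterior
powers of $G_a$ have degree at most two in $s_a$, so the same is true of $D$. A
reflection of all three spins conjugates $D$. Thus $\operatorname{Re}D$ is
$O(3)$-invariant, and it is a polynomial of degree at most three in $x,y,z$.

For coplanar spins, frames with a common normal give $D=\det(u^2+\hat KK')$. The
difference between $\operatorname{Re}D$ and this determinant is therefore a
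constant multiple of the irreducible cubic $\Theta$. For an orthonormal triple,
the off-diagonal entries of $\hat K_s+u\Sigma$ form a single six-cycle. The two
terms of the determinant that go around this cycle have a purely imaginary sum,
and the others give
\[
\operatorname{Re}D=(1+u^2)^3-3g(1+u^2)+3g^2-g^3 .
\]
In this case $\det(u^2+\hat KK')=(1+u^2)^3-3g(1+u^2)+2r$. This proves
\eqref{ReD}.

With $p=x^2+y^2+z^2$, direct expansion gives
\begin{align*}
\det(u^2+\hat KK')={}&u^6+u^4\big(3+2g(x+y+z)\big)+d(1-gp+2rxyz)\\
&+u^2\big((1-g)(3-gp)+2(g^2-r)(xy+yz+zx)+2(g-r)(x+y+z)\big).
\end{align*}
Our constraint says that the non-negative numbers $1+x,1+y,1+z$ sum to $2$. Let
$E_2,E_3$ be their second and third elementary symmetric functions. Then
$0\le E_3\le\frac29E_2$ and $\Theta=2E_3$, and \eqref{ReD} becomes
\begin{equation}\label{diff}
\operatorname{Re}D-D_0=2(g-r)u^2E_2
+\Big\{2(g-r)dE_2+2\big((1-g)^3-d(1-r)\big)E_3\Big\}.
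\end{equation}
The expression in braces is non-negative at $E_3=0$. At $E_3=\frac29E_2$ it is
$\frac29E_2$ times
\[
q=d(9g-7r-2)+2(1-g)^3 .
\]
For fixed $g$, $q$ is concave in $r$ on the interval given by $|r|\le g^{3/2}$
and $d\ge0$. At an endpoint with $d=0$, clearly $q\ge0$. At any other endpoint we
have $g=b^2$ and $r=b^3$ with $-\frac12\le b\le1$, and then
$q=b^2(1-b)^3(9+16b)\ge0$. So the braces in \eqref{diff} are non-negative, and
\eqref{logdet} gives $w(s)-w_0\ge cE_2$.

Finally, suppose that $z$ is the largest of $x,y,z$. Then $1+z\ge\frac23$, and
\[
|s_1-e_3|^2+|s_2-e_3|^2=2(1+x)+2(1+y)\le3E_2 .
\]
Hence $\delta(s)^2\le CE_2$, and \eqref{select} follows.

\subsection{Bounds for the Quadratic Hamiltonian}\label{app:quad}

We prove Lemma~\ref{quad}. Taking the residue of the resolvent of $\sigma\hat K$
at $-\nu$ gives
\[
\Gamma(k)=\frac\sigma2+\frac{\operatorname{adj}(\hat K+\nu\sigma)}{P'(-\nu)}.
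\]
By symmetry, $\Gamma_{xy}$ takes one value $\Gamma_1$ on up-up bonds and one
value $\Gamma_2$ on up-down bonds. They are
\[
\Gamma_1=\Big\langle\frac{r-g+g\nu}{P'(-\nu)}\Big\rangle_k,\qquad
\Gamma_2=\Big\langle\frac{r-g-g\nu}{P'(-\nu)}\Big\rangle_k .
\]
Thus $t_-=6\Gamma_1+3\Gamma_2$ and $t_+=-3\Gamma_2$. The quadratic form of $V$ is
\[
t\sum_x\sigma_x|f_x|^2
-\sum_{\langle x,y\rangle}\Gamma_{xy}|\sigma_xf_x-\sigma_yf_y|^2.
\]
The kernel of $\hat K(0)$ is spanned by $v_+=(1,-1,0)$ and $v_-=(1,1,-2)$, and
\begin{equation}\label{mass}
v_+\cdot V(0)v_+=2(t-t_-),\quad v_-\cdot V(0)v_-=2(t_+-t),\quad
v_+\cdot V(0)v_-=0.
\end{equation}
So $V(0)$ is positive definite on this kernel, and $K_S(k)\ge c\lambda^2$, where
$\lambda=|k|+S^{-1/2}$. It follows that $\sigma K_S(k)$ has two positive
eigenvalues and one negative eigenvalue, all of modulus at least $c\lambda^2$.

Say that a symbol has \emph{degree} $p$ if its derivatives of order $j$ are
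bounded by $C_j\lambda^{p-j}$. Away from $k=0$, the positive and negative
spectral projections are smooth in $k$ and $1/S$. At $k=0$ and $1/S=0$, the
matrix $\sigma K_S$ has the simple eigenvalue $3$ and the kernel spanned by
$v_\pm$.

Near this point, $\sigma K_S$ is analytic in the three variables
$1-\operatorname{Re}\gamma$, $\operatorname{Im}\gamma$ and $1/S$, which have
degrees $2,3,2$. Apply the Riesz projection of the two small eigenvalues to
$v_\pm$, and use the resulting vectors as a basis. This reduces $\sigma K_S$ to
an analytic $2\times2$ matrix that vanishes at the origin. If
$\operatorname{Im}\gamma=0$, the reduced matrix is diagonal, by the symmetry
exchanging the two up sublattices. Its off-diagonal entries therefore have degree
$3$, while its eigenvalues are separated by $c\lambda^2$.

Consequently, the small eigenvalues have degree $2$, and the spectral
projections are constants plus symbols of degree $1$. The constant parts of the
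two small projections have ranges $\mathbb Cv_\pm$. The same representation shows
that the projections differ from their values at $1/S=0$ by at most $CS^{-1/2}$.

The matrix $\sigma\sgn(\sigma K_S)$ is positive definite, and both it and its
inverse $\sgn(\sigma K_S)\sigma$ are bounded. Put
$U=(\sgn(\sigma K_S)\sigma)^{1/2}$. Then $U\sigma U=\sigma$ and
$U^{-1}\sigma K_SU=\sigma\omega$, and $\omega$ commutes with $\sigma$. By the
preceding paragraph, $U^{\pm1}$, $\ln U$ and $\omega^{1/2}$ are constants plus
symbols of degree $1$ near $k=0$, and $\omega^{-1/2}$ has degree $-1$.

A symbol of degree $p$ supported where $\lambda$ is comparable to $2^{-j}$ has a
kernel bounded by $C_q2^{-j(p+2)}(1+2^{-j}|x|)^{-q}$, for every $q$. Summing over
$2^j\le C\sqrt S$ proves (a). For $e^{-u\eps}$, each such piece has an additional
factor $e^{-cuS4^{-j}}$, and the large eigenvalue contributes a factor
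$e^{-cuS}$. This proves (b).

The first part of (c) was shown above. The second is the identity
$\Tr\sgn(\sigma K_S(k))=\Tr\sigma$. The linear forms in (d) annihilate $v_+$ in
the case of $p$, and $v_-$ in the case of $q$. On the corresponding small
eigenspace they therefore have degree $1$. After multiplication by
$\omega^{-1/2}$ they have degree $0$, which proves (d). For (e), take a smooth
even cut-off function of $S^{\eta/8}k$ that equals $1$ near the origin. Finally,
(f) follows from \eqref{mass} by first order perturbation theory, since
$v_\pm\cdot\sigma v_\pm=\pm2$.

\begin{thebibliography}{NSY2}
\bibitem[ACS]{ACS} J. Alicea, A. V. Chubukov and O. A. Starykh, Quantum
stabilization of the 1/3-magnetization plateau in Cs$_2$CuBr$_4$,
Phys. Rev. Lett. 102 (2009), 137201.
\bibitem[BCS]{BCS} M. Biskup, L. Chayes and S. Starr, Quantum spin systems at
positive temperature, Commun. Math. Phys. 269 (2007).
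\bibitem[BKU]{BKU} C. Borgs, R. Koteck\'y and D. Ueltschi, Low temperature phase
diagrams for quantum perturbations of classical spin systems,
Commun. Math. Phys. 181 (1996).
\bibitem[BHM]{BHM} S. Bravyi, M. B. Hastings and S. Michalakis, Topological
quantum order: stability under local perturbations, J. Math. Phys. 51 (2010),
093512.
\bibitem[BS]{BS} B. Brietzke and J. P. Solovej, The second-order correction to
the ground state energy of the dilute Bose gas, Ann. Henri Poincar\'e 21 (2020).
\bibitem[CG]{CG} A. V. Chubukov and D. I. Golosov, Quantum theory of an
antiferromagnet on a triangular lattice in a magnetic field,
J. Phys.: Condens. Matter 3 (1991), 69.
\bibitem[CLY]{CLY} J. G. Conlon, E. H. Lieb and H.-T. Yau, The $N^{7/5}$ law for
charged bosons, Commun. Math. Phys. 116 (1988).
\bibitem[DFF]{DFF} N. Datta, R. Fern\'andez and J. Fr\"ohlich, Low-temperature
phase diagrams of quantum lattice systems I, J. Stat. Phys. 84 (1996).
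\bibitem[De]{De} A. Deleporte, Low-energy spectrum of Toeplitz operators with a
miniwell, arXiv:1610.05902.
\bibitem[KM]{KM} H. Kawamura and S. Miyashita, Phase transition of the Heisenberg
antiferromagnet on the triangular lattice in a magnetic field,
J. Phys. Soc. Jpn. 54 (1985), 4530.
\bibitem[Li]{Li} E. H. Lieb, The classical limit of quantum spin systems,
Commun. Math. Phys. 31 (1973).
\bibitem[LR]{LR} E. H. Lieb and D. W. Robinson, The finite group velocity of
quantum spin systems, Commun. Math. Phys. 28 (1972).
\bibitem[LS]{LS} E. H. Lieb and J. P. Solovej, Ground state energy of the
one-component charged Bose gas, Commun. Math. Phys. 217 (2001).
\bibitem[Me]{Me} A. Melin, Lower bounds for pseudo-differential operators,
Ark. Mat. 9 (1971).
\bibitem[NSY1]{NSY1} B. Nachtergaele, R. Sims and A. Young, Quasi-locality bounds
for quantum lattice systems I, J. Math. Phys. 60 (2019), 061101.
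\bibitem[NSY2]{NSY2} B. Nachtergaele, R. Sims and A. Young, Quasi-locality bounds
for quantum lattice systems II, arXiv:2010.15337.
\bibitem[On]{On} T. Ono et al., Magnetization plateau in the frustrated quantum
spin system Cs$_2$CuBr$_4$, Phys. Rev. B 67 (2003), 104431.
\bibitem[Sh]{Sh} Y. Shirata, H. Tanaka, A. Matsuo and K. Kindo, Experimental
realization of a spin-1/2 triangular-lattice Heisenberg antiferromagnet,
Phys. Rev. Lett. 108 (2012), 057205.
\bibitem[Ya]{Ya} D. A. Yarotsky, Ground states in relatively bounded quantum
perturbations of classical lattice systems, Commun. Math. Phys. 261 (2006).
\bibitem[YL]{YL} C. Yin and A. Lucas, Robust symmetry breaking in gapless quantum
magnets, arXiv:2603.13212.
\end{thebibliography}
\end{document}
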